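\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoreme}{Th\'eor\`eme}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\centerline{Partial Differential Equations}
\bigskip
\begin{center}
{\Large\bf Global solutions of polynomial growth\\[2pt] for the thin obstacle problem}
\end{center}
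\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the global solutions of polynomial growth of the thin obstacle problem in $\R^{d+1}$, with no assumption on the contact set. An explicit linear map puts the solutions growing at most like $|X|^{2k+1}$ in one-to-one correspondence with the polynomials of degree at most $2k$ on $\R^d$. The proof rests on a weighted positivity property of the half-Laplacian, read off from its action on complex powers. In the cubic case we obtain Barenblatt profiles supported on paraboloids, and also solutions whose positivity set is not convex.

\medskip
\noindent{\bf R\'esum\'e}

\smallskip
\noindent{\bf Solutions globales \`a croissance polynomiale du probl\`eme de l'obstacle mince.}
Nous classifions ces solutions sans hypoth\`ese sur l'ensemble de contact. Celles qui croissent au plus comme $|X|^{2k+1}$ sont en bijection avec les polyn\^omes de degr\'e au plus $2k$. Dans le cas cubique, on trouve des profils de Barenblatt port\'es par des parabolo\"{\i}des, ainsi que des ensembles de positivit\'e non convexes.
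\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}

On cherche les fonctions $u(x,y)$, harmoniques pour $x\in\R^d$, $y>0$, telles que $u\ge0$, $\partial_yu\le0$ et $u\,\partial_yu=0$ sur $\{y=0\}$. Si $u$ cro\^{\i}t au plus comme $|(x,y)|^{2k+1}$, elle est la somme d'une int\'egrale de Poisson modifi\'ee de sa trace et d'un polyn\^ome harmonique impair en $y$, voir \eqref{rep}. Notons $\Pi_ku$ la d\'eriv\'ee en $y$ de ce polyn\^ome sur $\{y=0\}$.

\begin{theoreme}[Classification]
Pour tout polyn\^ome $f$ de degr\'e au plus $2k$ sur $\R^d$, il existe une et une seule solution $u$ ayant cette croissance et v\'erifiant $\Pi_ku=f$. La correspondance est un hom\'eomorphisme.
\end{theoreme}

La preuve utilise le symbole de Mellin de $(-\Delta)^{1/2}$. C'est un quotient de fonctions Gamma, dont la partie r\'eelle est positive sur la droite verticale d'abscisse $2k+1$.

\section{Introduction}

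This note deals with the thin obstacle (or Signorini) problem
\begin{equation}\label{top}
\Delta u=0\quad\text{for } y>0,\qquad\quad \phi\ge0,\quad m\ge0,\quad \phi\,m=0\quad\text{in }\R^d,
\end{equation}
where $d\ge1$, $X=(x,y)\in\R^d\times[0,\infty)$, and
\[
\phi(x)=u(x,0),\qquad m(x)=-\partial_yu(x,0).
\]
A solution defined in the whole half-space is called \emph{global}. The sets $\{\phi=0\}$ and $\{\phi>0\}$ are its \emph{contact set} and its \emph{positivity set}.

Identify $z\in\R^d$ with $(z,0)$, and let $P(X,z)=c_d\,y\,|X-z|^{-d-1}$ be the Poisson kernel. If $u$ is the Poisson integral of $\phi$, then $m=\Lambda\phi$, where $\Lambda=(-\Delta)^{1/2}$ is the Fourier multiplier $|\xi|$. In real variables,
\begin{equation}\label{Lam}
\Lambda\phi(x)=c_d\,\mathrm{p.v.}\!\int\frac{\phi(x)-\phi(z)}{|x-z|^{d+1}}\dd z,
\qquad
[\phi]^2:=(\Lambda\phi,\phi)=\frac{c_d}2\iint\frac{(\phi(x)-\phi(z))^2}{|x-z|^{d+1}}\dd x\dd z .
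\end{equation}
Thus \eqref{top} is an obstacle problem for a nonlocal operator. Global solutions arise as limits of rescaled local ones. Their polynomial growth can be of arbitrarily high order, in which case the integrals \eqref{Lam} diverge.

For the classical obstacle problem, the classification of global solutions was completed by S.~Eberle, A.~Figalli and G.~S.~Weiss \cite{EFW}. For \eqref{top} the question has remained open, see the introduction of \cite{FY}. Two extreme situations are understood, for $d\ge2$ and polynomial growth.

When the contact set is compact, Eberle, X.~Ros-Oton and Weiss \cite{ERW} proved that solutions correspond bijectively to the harmonic polynomials which they approach at infinity. Eberle and H.~Yu \cite{EY} showed that this contact set is an ellipsoid if the growth is quadratic. When the positivity set is bounded, a similar bijection is due to X.~Fern\'andez-Real and Yu \cite{FY}. Their conjecture that such a positivity set is an ellipsoid if the growth is cubic was recently proved by S.~Kitano \cite{K}. It is also shown in \cite{FY} that contact sets can approximate any compact set. A general classification must therefore be a parametrization, and cannot be a list of shapes.

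In both situations the problem is linear near infinity, and the comparison principle gives uniqueness. Here we treat \emph{all global solutions of polynomial growth}, in every dimension (Theorem~\ref{main}). The free boundary may be unbounded, and nothing needs to be known about blow-downs. As an application, we show that the conjecture of \cite{FY} fails if the boundedness assumption is dropped (Proposition~\ref{nonconvex}).

The explicit solutions of Section~3 rest on the device by which P.~Biler, C.~Imbert and G.~Karch \cite{BIK} found Barenblatt profiles for a nonlocal porous medium equation. Bessel integrals evaluate the nonlocal operator on power-type profiles in closed form, and for special exponents the result degenerates to a polynomial (see also \cite{D,DKK}). Our main proof uses a similar closed form, for the complex powers $|x|^\sigma$ times spherical harmonics. On the vertical line through a degenerate exponent, the resulting quotient of Gamma functions has nonnegative real part. This makes \eqref{top} a monotone variational inequality in a weighted space, and monotonicity replaces the comparison principle.

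The use of Mellin symbols to prove weighted inequalities is classical, \textit{cf.} \cite{Y,CCF}, and so are Poisson kernels corrected by Taylor polynomials, \textit{cf.} \cite{ST}. Step~1 of the proof of Theorem~\ref{main} is close in spirit to the sign argument of \cite{FS}.

\section{Global solutions}

Problem \eqref{top} is invariant under $u\mapsto a\,u(bX)$ for all $a,b>0$, so it singles out no growth rate. We fix an integer $k\ge0$ and put
\begin{equation}\label{par}
j=2k,\qquad N=d+2j+1,\qquad w(z)=1+|z|^N,\qquad \theta(z)=\frac{|z|^N}{w(z)} .
\end{equation}
We write $\jb X=1+|X|$. Balls of $\R^d$ centered at $0$ are denoted by $B_R$, and upper half-balls of $\R^{d+1}$ by $B_R^+$. The space $\cP_j$ of real polynomials of degree at most $j$ on $\R^d$ carries any fixed norm. For $f\in\cP_j$,
\[
Ef(x,y)=\sum_{n\ge0}(-1)^n\frac{y^{2n+1}}{(2n+1)!}\,\Delta^nf(x)
\]
is the only harmonic polynomial which is odd in $y$ and satisfies $\partial_yEf(\cdot,0)=f$.

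\begin{definition}[Solutions of order at most $2k+1$]
The set $\cS_k$ consists of the functions $u\in C^1(\R^d\times[0,\infty))$ which satisfy \eqref{top} and for which $\jb X^{-2k-1}u(X)$ is bounded. It is endowed with locally uniform convergence.
\end{definition}

The $C^1$ assumption is no restriction, by the following known result (\cite{AC}, \cite[Ch.~9]{PSU}). Let $u\in H^1(B_1^+)$ have a nonnegative trace on $\{y=0\}$. Assume that $\int\nabla u\cdot\nabla v\ge0$ for each $v\in H^1(B_1^+)$ which vanishes near the curved boundary and satisfies $u+v\ge0$ on $\{y=0\}$. Then \eqref{top} holds pointwise in $B_1^+$ and on $B_1$, and
\begin{equation}\label{reg}
\|u\|_{C^{1,1/2}(\overline{B^+_{1/2}})}\le C\|u\|_{L^1(B_1^+)} .
\end{equation}
The $L^1$ norm suffices because the even extension of $|u|$ is subharmonic. Conversely, $C^1$ solutions satisfy this variational inequality, by Green's formula.

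Let $t(X,z)$ be the Taylor polynomial of degree $j$, at $X=0$, of the function $X\mapsto c_d|X-z|^{-d-1}$. Then $y\,t(X,z)$ is a Taylor polynomial of $P(\cdot,z)$, so it is harmonic and odd in $y$. Define
\[
K(X,z)=P(X,z)-y\,\theta(z)\,t(X,z),\qquad V\phi(X)=\int K(X,z)\phi(z)\dd z .
\]
The term of degree $n$ in $t$ is bounded by $C|X|^n|z|^{-d-1-n}$. Hence, for $R\ge1$ and $|X|\le R$,
\begin{align}
|\theta\, t(X,z)|&\le CR^{j}\jb z^{-d-1-j} &&\text{if } |z|\le 2R,\label{K1}\\
\bigl|c_d|X-z|^{-d-1}-\theta\, t(X,z)\bigr|&\le CR^{j+1}\jb z^{-d-2-j} &&\text{if } |z|\ge 2R.\label{K2}
\end{align}

Let $u\in\cS_k$ have trace $\phi$. By these bounds, $V\phi$ is harmonic, has boundary values $\phi$, and is $O(R^{j+1}\log R)$ in $B_R^+$ as $R\to\infty$. Odd reflection and Liouville's theorem, applied to $u-V\phi$, give
\begin{equation}\label{rep}
u=V\phi+Ef\qquad\text{for a unique } f\in\cP_{2k}.
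\end{equation}
We set $\Pi_ku=f$. This polynomial is a linear function of $u$.

\begin{theorem}[Classification]\label{main}
Let $d\ge1$ and $k\ge0$. For every $f\in\cP_{2k}$ there is exactly one $u\in\cS_k$ such that $\Pi_ku=f$. It satisfies
\begin{equation}\label{size}
|u(X)|\le C(d,k)\,\|f\|\,\jb X^{2k+1},
\end{equation}
and $\Pi_k$ is a homeomorphism of $\cS_k$ onto $\cP_{2k}$.
\end{theorem}

Every global solution of polynomial growth belongs to some $\cS_k$. For $k=0$, the constants $f>0$ give the positive constant solutions, and the constants $f\le0$ give $u=fy$.

\begin{remark}
If $\phi$ has compact support, then $u-E\tilde f\to0$ at infinity, where $\tilde f=f-\int\theta(z)t(\cdot,z)\phi(z)\dd z$. This is the asymptotic datum used in \cite{FY}. In general there is no asymptotic polynomial, as the solution $\Re(x_1+iy)^{3/2}$ shows, and this is why $\Pi_k$ is normalized at unit scale. Theorem~\ref{main} does not say which degrees of homogeneity occur.
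\end{remark}

For $\phi\in H^{1/2}(\R^d)$ with compact support, the normal derivative $-\partial_yV\phi(\cdot,0)$ equals
\begin{equation}\label{A}
\cA\phi(x)=\Lambda\phi(x)+\int\theta(z)\,t(x,z)\,\phi(z)\dd z .
\end{equation}
We keep the notation $\cA\phi=-\partial_yV\phi(\cdot,0)$ for $\phi\in C^{1,1/2}_{\rm loc}$ with $|\phi|\le C\jb x^{j+1}$. In that case the integrands in \eqref{Lam} and \eqref{A} are added before integrating, and the integral converges by \eqref{K2}. Thus \eqref{rep} gives
\begin{equation}\label{flux}
m=\cA\phi-f .
\end{equation}
Both existence and uniqueness come from the next inequality, in which the value of $N$ matters.

\begin{lemma}[Weighted positivity]\label{key}
There is $c=c(d,k)>0$ such that every real $\psi\in H^{1/2}(\R^d)$ with compact support satisfies
\begin{equation}\label{pos}
\bigl(\cA(w\psi),\psi\bigr)\ \ge\ [\psi]^2+c\Bigl(\int|x|^{j}\psi\dd x\Bigr)^2 .
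\end{equation}
\end{lemma}

For example, if $d=1$ and $k=0$, the left-hand side equals $[\psi]^2+[x\psi]^2+\frac1{2\pi}(\int\psi)^2$.

\begin{proof}
\emph{Reduction.} We have $\theta w=|z|^N$, and $|z|^Nt(x,z)$ is locally bounded. So both sides of \eqref{pos} are continuous in $H^{1/2}$ on functions supported in a fixed ball. Since a point has zero $H^{1/2}$ capacity, we may assume that $\psi\in C_c^\infty(\R^d\setminus\{0\})$, and that $\psi$ has a finite expansion in real orthonormal spherical harmonics. For $d=1$ there are two such harmonics, of degrees $0$ and $1$.

Put $\varphi=|x|^N\psi$. Then
\[
\cA(w\psi)=\Lambda\psi+h,\qquad h=\Lambda\varphi+\int t(\cdot,z)\varphi(z)\dd z .
\]
Near the origin, $\Lambda\varphi(x)=-c_d\int|x-z|^{-d-1}\varphi(z)\dd z$. Hence $h$ is $\Lambda\varphi$ minus its Taylor polynomial of degree $j$ at $0$. We have to bound from below
\[
J=\int|x|^{-N}\varphi\, h\dd x .
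\]
The map $\varphi\mapsto h$ preserves each spherical harmonic, so $J$ is a sum over the harmonics. Consider one of them, $Y$, of degree $\ell$. A function of the form $F(|x|)Y(x/|x|)$ will be identified with its radial factor $F$, and we let $MF(\sigma)=\int_0^\infty F(r)r^{-\sigma-1}\dd r$. The function $M\varphi$ is entire and decays rapidly in vertical strips.

\smallskip
\emph{The symbol.} For $0<\Re\lambda<d$, the unitary Fourier transform of $|x|^{-\lambda}Y$ is
\[
(-i)^\ell\, b(\lambda)\,|\xi|^{\lambda-d}\,Y,\qquad 
b(\lambda)=2^{\frac d2-\lambda}\,\frac{\Gamma\bigl(\frac{\ell+d-\lambda}2\bigr)}{\Gamma\bigl(\frac{\ell+\lambda}2\bigr)} .
\]
This is Weber's integral of a Bessel function against a power, see \cite[Ch.~IV, Th.~4.1]{SW}. Test the formula against $\Lambda\varphi$, which is integrable and bounded together with its Fourier transform. Test it also against $\varphi$. The second identity extends meromorphically to all $\Re\lambda>0$, because $\varphi$ vanishes near $0$, and we use it at $\lambda+1$. Comparing the two identities gives
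\[
\int\Lambda\varphi\;|x|^{-\lambda}Y\dd x=\frac{b(\lambda)}{b(\lambda+1)}\int\varphi\;|x|^{-\lambda-1}Y\dd x .
\]
With $\lambda=\sigma+d-1$, this reads $M(\Lambda\varphi)(\sigma-1)=\Theta_\ell(\sigma)M\varphi(\sigma)$ for $1-d<\Re\sigma<1$, where
\begin{equation}\label{symbol}
\Theta_\ell(\sigma)=2\,g\Bigl(\frac{\ell-\sigma}2\Bigr)\,g\Bigl(\frac{\ell+d-1+\sigma}2\Bigr),
\qquad g(\zeta)=\frac{\Gamma(\zeta+\frac12)}{\Gamma(\zeta)} .
\end{equation}
Split the integral $M(\Lambda\varphi)(\sigma-1)$ at $r=1$ and integrate the Taylor terms explicitly. This shows that its meromorphic continuation equals $Mh(\sigma-1)$ in the strip $j+1<\Re\sigma<j+2$. For $0<\varepsilon<1$, Plancherel's formula in the variable $\log r$ now yields
\begin{equation}\label{planch}
\int_0^\infty r^{-2j-1-2\varepsilon}\varphi\,h\,\frac{\mathrm{d}r}r
=\frac1{2\pi}\int_\R\Re\Theta_\ell(\sigma)\,|M\varphi(\sigma)|^2\dd\tau,
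\qquad \sigma=j+1+\varepsilon+i\tau .
\end{equation}
Since $d-N=-2j-1$, the left-hand side tends to $J$ as $\varepsilon\to0$.

\smallskip
\emph{The sign.} We claim that $\Re\Theta_\ell(j+1+i\tau)\ge0$ for $\tau\ne0$. By conjugation, assume $\tau>0$. If $\Re\zeta\ge0$ and $\Im\zeta>0$, Gauss's product formula for $\Gamma$ gives
\[
\arg g(\zeta)=\sum_{n\ge0}\Bigl(\arg(\zeta+n)-\arg\bigl(\zeta+n+\tfrac12\bigr)\Bigr)\in\Bigl[0,\frac\pi2\Bigr],
\]
because the numbers $\arg(\zeta+\frac n2)$ decrease from $\arg\zeta\le\frac\pi2$ to $0$. In particular, the second factor $g$ in \eqref{symbol} has its argument in $[0,\frac\pi2]$.

It therefore suffices to show that the first factor $g(\zeta_1)$, where $\zeta_1=\frac12(\ell-j-1-i\tau)$, has its argument in $[-\frac\pi2,0]$. For $\ell\ge j+1$ this follows by conjugation. For $\ell\le j$ we use Euler's reflection formula, in the form
\begin{equation}\label{refl}
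g(\zeta)=\tan(\pi\zeta)\,g\bigl(\tfrac12-\zeta\bigr).
\end{equation}
Since $2\Re\zeta_1$ is an integer and $\Im\zeta_1<0$, the number $\tan(\pi\zeta_1)$ has argument exactly $-\frac\pi2$. Moreover $\arg g(\frac12-\zeta_1)\in[0,\frac\pi2]$. The claim follows.

\smallskip
\emph{The pole.} In the strip $j+1\le\Re\sigma\le j+\frac32$ we can write
\[
\Theta_\ell(\sigma)=\frac{\varrho_\ell}{\sigma-j-1}+\widetilde\Theta_\ell(\sigma),
\]
with $\widetilde\Theta_\ell$ holomorphic and, by Stirling's formula, of polynomial growth. By \eqref{refl},
\[
\varrho_\ell=\frac4\pi\,g\Bigl(\frac{j+2-\ell}2\Bigr)\,g\Bigl(\frac{\ell+d+j}2\Bigr)>0\qquad\text{if } j-\ell\in\{0,2,4,\dots\},
\]
and $\varrho_\ell=0$ otherwise. On the line $\Re\sigma=j+1$ the polar term is purely imaginary, so $\Re\widetilde\Theta_\ell\ge0$ there. Letting $\varepsilon\to0$ in \eqref{planch}, we obtain $J\ge\frac12\varrho_\ell\,M\varphi(j+1)^2$.

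Thus every harmonic gives a nonnegative contribution. Since $j$ is even, $\varrho_0>0$. For the constant harmonic, $M\varphi(j+1)=|S^{d-1}|^{-1/2}\int|x|^j\psi\dd x$. This proves \eqref{pos}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: integrability of the trace.} We show that each $u\in\cS_k$ satisfies
\begin{equation}\label{dini}
\int\phi(z)\jb z^{-d-1-j}\dd z<\infty .
\end{equation}
The growth assumption alone would allow a logarithmic divergence.

At the point $X=(0,y)$ we have $P-yt=c_d\,y\,|z|^{-d-1}r_k(y^2/|z|^2)$, where $r_k(\tau)$ is $(1+\tau)^{-(d+1)/2}$ minus its Taylor polynomial of degree $k$. By Taylor's formula, $(-1)^{k+1}r_k(\tau)$ is a positive multiple of
\[
\int_0^\tau(\tau-s)^k(1+s)^{-k-\frac{d+3}2}\dd s .
\]
So it is nonnegative, and it is at least $c\tau^k$ for $\tau\ge1$. Write \eqref{rep} at this point as
\begin{equation}\label{axis}
u(0,y)=Ef(0,y)+\int\theta\,(P-yt)\,\phi\dd z+\int P\,\frac\phi w\dd z .
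\end{equation}
The last integral is bounded, because $\phi/w$ is. The first integrand has a fixed sign, because $\phi\ge0$. Hence, for $y\ge1$,
\[
y^{j+1}\int_{|z|\le y}\theta\,\phi\,|z|^{-d-1-j}\dd z\le Cy^{j+1},
\]
and \eqref{dini} follows on letting $y\to\infty$.

\smallskip
\emph{Step 2: uniqueness.} Let $u_1,u_2\in\cS_k$ satisfy $\Pi_ku_1=\Pi_ku_2$, and put $\phi=\phi_1-\phi_2$. By \eqref{flux} and \eqref{top},
\begin{equation}\label{mono}
\phi\,\cA\phi=(\phi_1-\phi_2)(m_1-m_2)=-\phi_1m_2-\phi_2m_1\le0 .
\end{equation}
Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and let $\phi^R=\chi(\cdot/R)\,\phi$ for $R\ge1$. By \eqref{K2}, $\cA\phi^R\to\cA\phi$ pointwise as $R\to\infty$. We claim that
\begin{equation}\label{dom}
|\cA\phi^R(x)|\le C\jb x^{j},\qquad\text{with $C$ independent of $R$.}
\end{equation}
Let $S=\jb x$. The estimate \eqref{reg}, rescaled, gives
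\[
|\phi^R(x+z)+\phi^R(x-z)-2\phi^R(x)|\le CS^{j-\frac12}|z|^{\frac32}\qquad\text{for } |z|\le S/2 .
\]
The cutoff is harmless here: the left-hand side vanishes if $S\ge8R$, and otherwise its derivatives of order $n$ are $O(S^{-n})$. So the region $|z-x|\le S/2$ contributes $O(S^j)$ to $\Lambda\phi^R(x)$ in \eqref{Lam}. So does the term containing $\phi^R(x)$ outside that region. By \eqref{K1} and \eqref{K2}, the rest of $\cA\phi^R(x)$ is bounded by $CS^j\int|\phi|\jb z^{-d-1-j}\dd z$, and this integral is finite by Step~1. This proves \eqref{dom}.

Since $N-j=d+1+j$, the functions $w^{-1}\phi^R\cA\phi^R$ are dominated by the integrable function $C|\phi|\jb x^{-d-1-j}$. Fatou's lemma, Lemma~\ref{key} with $\psi=\phi^R/w$, and \eqref{mono} give
\[
[\phi/w]^2\le\liminf_{R\to\infty}\,[\phi^R/w]^2\le\lim_{R\to\infty}\int\frac{\phi^R\,\cA\phi^R}w\dd x=\int\frac{\phi\,\cA\phi}w\dd x\le0 .
\]
So $\phi/w$ is constant. As it tends to $0$ at infinity, $\phi=0$, and $u_1=u_2$ by \eqref{rep}.

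\smallskip
\emph{Step 3: existence.} Fix $f\in\cP_j$ and $\rho\ge2$. Let $H_\rho$ be the space of real functions in $H^{1/2}(\R^d)$ supported in $\overline{B_\rho}$. The bilinear form $(\cA(w\psi),\eta)$ is bounded on $H_\rho$, and it is coercive by Lemma~\ref{key}. The Lions--Stampacchia theorem \cite{LS} solves the variational inequality for any bounded coercive form, symmetric or not, on a nonempty closed convex set. It provides $0\le\psi_\rho\in H_\rho$ such that $\phi_\rho=w\psi_\rho$ satisfies
\begin{equation}\label{VI}
(\cA\phi_\rho-f,\ \eta-\psi_\rho)\ge0\qquad\text{for all } 0\le\eta\in H_\rho .
\end{equation}

Let $I=\int|x|^j\psi_\rho\dd x$. Taking $\eta=0$ and using \eqref{pos}, we find
\[
[\psi_\rho]^2+cI^2\le\int f\psi_\rho\dd x\le C\|f\|\Bigl(I+\int_{B_1}\psi_\rho\dd x\Bigr)\le C\|f\|\bigl(I+[\psi_\rho]\bigr).
\]
The last inequality holds because the means of $\psi_\rho$ over $B_1$ and over $B_2\setminus B_1$ differ by at most $C[\psi_\rho]$. Consequently,
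\begin{equation}\label{apriori}
\int\phi_\rho\jb z^{-d-1-j}\dd z\le C\int\psi_\rho\jb z^{j}\dd z\le C\|f\| ,
\end{equation}
with $C$ depending only on $d$ and $k$.

Put $u_\rho=V\phi_\rho+Ef$. It is the Poisson integral of $\phi_\rho$ plus an odd harmonic polynomial, so it lies in $H^1(B_\rho^+)$ and has trace $\phi_\rho$. Let $v\in H^1(B_\rho^+)$ vanish near the curved boundary, with trace $v_0\ge-\phi_\rho$. With $\delta=(1+\rho^N)^{-1}$, the function $\eta=\psi_\rho+\delta v_0$ satisfies $\eta\ge\delta(\phi_\rho+v_0)\ge0$. By \eqref{VI},
\[
\int_{B_\rho^+}\nabla u_\rho\cdot\nabla v\dd X=(\cA\phi_\rho-f,\ v_0)\ge0 .
\]
So $u_\rho$ solves \eqref{top} in $B_\rho^+$.

From \eqref{K1}, \eqref{K2} and $\int P(X,z)\dd x=1$ we get, for all $z$ and all $R\ge1$,
\[
\int_{B_R^+}|K(X,z)|\dd X\le CR^{d+j+2}\jb z^{-d-1-j}.
\]
Together with \eqref{apriori} and \eqref{reg}, this gives $|u_\rho|\le C\|f\|R^{j+1}$ in $B_{R/2}^+$ for $1\le R\le\rho$. By \eqref{reg} again, along a sequence $\rho\to\infty$ the functions $u_\rho$ converge locally in $C^1$ to some $u\in\cS_k$ satisfying \eqref{size}.

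For fixed $X$ and large $S$, \eqref{K2} and \eqref{apriori} give $\int_{|z|>S}|K(X,z)|\phi_\rho\dd z\le C_X\|f\|/S$, uniformly in $\rho$. Hence $V\phi_\rho\to V\phi$ pointwise, where $\phi$ is the trace of $u$. Thus $u=V\phi+Ef$, that is, $\Pi_ku=f$.

\smallskip
\emph{Step 4: continuity.} Let $f_n\to f$. By \eqref{size} and \eqref{reg}, the sequence $\Pi_k^{-1}f_n$ is locally precompact in $C^1$. By \eqref{size} and \eqref{K2} we can pass to the limit in \eqref{rep}, so each limit point equals $\Pi_k^{-1}f$. Hence $\Pi_k^{-1}$ is continuous, even for local $C^1$ convergence.

This map is positively homogeneous, and a nonzero solution cannot vanish identically on $B_1^+$. By compactness of the unit sphere of $\cP_j$, we get $\|\Pi_ku\|\le C\sup_{B_1^+}|u|$ on $\cS_k$. Therefore, if $u_n\to u$ in $\cS_k$, the sequence $\Pi_ku_n$ is bounded, and its only limit point is $\Pi_ku$.
\end{proof}

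The kernel $K$ is invariant under orthogonal transformations of $\R^d$, so $\Pi_k$ commutes with them. This has the following consequence.

\begin{corollary}\label{sym}
A solution $u\in\cS_k$ is invariant under an orthogonal transformation of the variable $x$ if and only if $\Pi_ku$ is. In particular, if $d=2$ and $u\in\cS_k$ is invariant under the rotation of angle $2\pi/p$ for an integer $p>2k$, then $u$ is radial in $x$.
\end{corollary}

\section{Cubic growth and Barenblatt profiles}

We now take $k=1$, so that $\cS_1$ is parametrized by the quadratic polynomials. A part of $\cS_1$ can be written down in terms of profiles of the type found in \cite{BIK}.

\begin{proposition}[Barenblatt solutions]\label{baren}
Let $Q\in\cP_2$ be concave and positive somewhere. Then $Q_+^{3/2}$ is the trace of a solution in $\cS_1$.
\end{proposition}

Strictly concave $Q$ give ellipsoids, which is the case studied in \cite{K}. The proposition shows that all elliptic paraboloids, and the cylinders over them, are positivity sets too.

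\begin{proof}
In one dimension, the Poisson integral of $(1-s^2)_+^{3/2}$ is $\Re\bigl((1-\zeta^2)^{3/2}-i\zeta^3+\frac32i\zeta\bigr)$ with $\zeta=s+iy$. Indeed, this harmonic function is bounded and has the right boundary values. Differentiating in $y$, we get
\begin{equation}\label{oneD}
\Lambda(1-s^2)_+^{3/2}=\tfrac32(1-2s^2)+3|s|\,(s^2-1)_+^{1/2}.
\end{equation}

Assume first that $Q$ is strictly concave, and let $\phi=Q_+^{3/2}$. We slice along lines, as is done for the ball in \cite{R}. By \eqref{Lam} in polar coordinates, $\Lambda\phi(x)$ is $\pi c_d/2$ times the integral, over $e\in S^{d-1}$, of the one-dimensional half-Laplacian of $s\mapsto\phi(x+se)$ at $s=0$. Write
\[
Q(x+se)=Q(x)+s\,e\cdot\nabla Q(x)-\beta(e)s^2,\qquad \beta(e)>0 .
\]
After a translation and a dilation, \eqref{oneD} shows that this one-dimensional quantity is at least
\[
\frac32\sqrt{\beta(e)}\,\Bigl(Q(x)-\frac{(e\cdot\nabla Q(x))^2}{4\beta(e)}\Bigr),
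\]
with equality if $Q(x)>0$. The bound also holds on lines which miss $\{Q>0\}$, since it is then nonpositive. Integrating in $e$, we obtain $F\in\cP_2$ such that $\Lambda\phi\ge F$, with equality on $\{\phi>0\}$. So the sum of $EF$ and the Poisson integral of $\phi$ belongs to $\cS_1$.

In general, let $u_\varepsilon\in\cS_1$ have trace $\phi_\varepsilon=(Q-\varepsilon|x|^2)_+^{3/2}$. Fix a closed ball on which $Q>0$. For small $\varepsilon>0$, \eqref{flux} gives $\Pi_1u_\varepsilon=\cA\phi_\varepsilon$ on this ball. As $\varepsilon\to0$, we have $\phi_\varepsilon\to Q_+^{3/2}$ pointwise, and in $C^2$ near the ball, with $0\le\phi_\varepsilon\le C\jb x^{3/2}$. Hence $\cA\phi_\varepsilon$ converges on the ball, and the polynomials $\Pi_1u_\varepsilon$ converge. By Theorem~\ref{main}, $u_\varepsilon$ converges in $\cS_1$, and the limit has trace $Q_+^{3/2}$.
\end{proof}

By analogy with \cite{EFW}, one could expect these limits of ellipsoids to be the only nonempty positivity sets of solutions with exactly cubic growth. Theorem~\ref{main} shows that there are others.

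\begin{proposition}[Nonconvex positivity sets]\label{nonconvex}
Let $d\ge2$, and let $u_\mu\in\cS_1$ be defined by $\Pi_1u_\mu=f_\mu:=-1-x_1^2+\mu x_2^2$. For all sufficiently small $\mu>0$, the solution $u_\mu$ has exactly cubic growth, and its positivity set is not convex.
\end{proposition}

\begin{proof}
For $k=1$, both integrals in \eqref{axis} are nonnegative. Hence
\[
u_\mu(0,y)\ge Ef_\mu(0,y)=\tfrac{1-\mu}3\,y^3-y,
\]
and the growth is exactly cubic if $\mu<1$.

The positivity set is not empty. Otherwise \eqref{flux} would give $m=-f_\mu$, which takes negative values when $\mu>0$. By Corollary~\ref{sym}, this set is symmetric under $x\mapsto-x$. Finally, $u_0=Ef_0$, for which $m(0)=1$. By Step~4 above, $-\partial_yu_\mu(0,0)>0$ for small $\mu$, so $u_\mu(0,0)=0$. A nonempty symmetric set which misses the origin is not convex.
\end{proof}

\begin{remark}
By \cite{K}, these positivity sets are unbounded. We have no explicit formula for them.
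\end{remark}

\end{document}
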